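\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\var}{\operatorname{Var}}
\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Esp}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hb}{\boldsymbol H}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}

\title{The Bogomolny--Schmit upper bound for the variance of the number of nodal domains of Random Spherical Harmonics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the number of nodal domains of the Gaussian spherical harmonic of degree $n$ has variance $O(n^{2+\eps})$ for every $\eps>0$. This is the upper bound predicted by the percolation model of Bogomolny \& Schmit, in the form stated by Nazarov \& Sodin. The Wiener Chaos expansion reduces the problem to showing that at most $n^{\eps}\sqrt s$ nodal lines of size $s$ meet a disc whose radius is $s$ wavelengths. We obtain this bound by a renormalization of the saddle points with small critical value.\\

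Nous d\'emontrons que le nombre de domaines nodaux de l'harmonique sph\'erique gaussienne de degr\'e $n$ a une variance en $O(n^{2+\eps})$ pour tout $\eps>0$, comme le pr\'edit le mod\`ele de Bogomolny et Schmit. Le d\'eveloppement en chaos de Wiener ram\`ene la question au d\'ecompte des longues lignes nodales, que nous effectuons par une renormalisation des points selles de petite valeur critique.
\end{abstract}

\section{Introduction and Main Result}

Let $S\subset\mathbb R^3$ be the sphere of radius $\nu=\sqrt{n(n+1)}$, with geodesic distance $d$. The real spherical harmonics of degree $n$ are the solutions of $\Delta h+h=0$ on $S$. The random spherical harmonic $f=f_n$ is the centered Gaussian solution with covariance
\begin{equation}\label{eq:K}
K(x,y)=\mathrm P_n\big(\cos(d(x,y)/\nu)\big),
\end{equation}
where $\mathrm P_n$ is the Legendre polynomial. Almost surely its zero set $Z(f)$ is a union of disjoint smooth loops, the \emph{nodal lines}. We study the \emph{number of nodal domains} $N(f)$, that is, the number of components of $S\setminus Z(f)$.

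Nazarov \& Sodin \cite{ns09} proved that $\Esp N(f_n)\sim an^2$ with $a>0$. In \cite{ns20} they observe that the heuristics of Bogomolny \& Schmit \cite{bs} suggest
\[
n^{2-\eps}<\var N(f_n)<n^{2+\eps},
\]
while the upper bound available to them is $O(n^{4-2/15})$. We prove the conjectured upper bound.

\begin{theorem}\label{main}
For every $\eps>0$ there is $C_\eps$ such that $\var N(f_n)\le C_\eps\, n^{2+\eps}$ for all $n\geq1$.
\end{theorem}

The lower bound and the limit law are not addressed here. The main step of the proof is a bound of independent interest. Let $M(s)$ be the number of nodal lines of diameter at least $s/2$ that meet a given disc of radius $s$. Comparison with the nodal length only gives $\Esp M(s)=O(s)$.

\begin{theorem}\label{long}
For every $\eps>0$ there is $C_\eps$ such that $\Esp M(s)^4\le C_\eps\, n^{\eps}s^2$ for all $n\ge2$ and $s\ge\log n$.
\end{theorem}

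In particular, with probability tending to one, at most $n^{1/2+\eps}$ nodal lines are macroscopic. A zonal harmonic has of the order of $n$ such lines.

\medskip
\noindent{\bf Background:}
Random spherical harmonics and their local limit, the random plane wave, are models for the eigenfunctions of chaotic systems. Bogomolny \& Schmit replace the signs at the saddle points by independent coin tosses, which turns nodal domains into critical percolation clusters. This is hard to justify. The covariance decays like $d^{-1/2}$, it changes sign, and a disc of radius $s$ contains about $s^2$ saddles but carries only about $s$ degrees of freedom.

\medskip
\noindent{\bf Previous works:}
The exponent $4-2/15$ comes from the concentration inequality of \cite{ns09}, and a lower bound $n^\sigma$ with some $\sigma>0$ is proved in \cite{ns20}. For the plane wave in a region of size $R$, Priya \cite{priya} obtained the upper bound $R^{4-1/8}$, and Beliaev, McAuley \& Muirhead \cite{bmmcov} obtained $R^{7/2}$. The latter authors also showed that the variance is at least of order $R^3$ at many non-zero levels \cite{bmm22}, and proved a CLT for fields with fast decay of correlations \cite{bmmclt}. Chaos expansions were applied to the nodal length by Marinucci, Rossi \& Wigman \cite{mrw}, and to cluster counts of the Gaussian free field by McAuley \& Muirhead \cite{mm}.

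\medskip
\noindent{\bf The techniques:}
We start from the scheme used by Aza\"{\i}s, Dalmao \& Le\'on \cite{adl} for zeros of trigonometric polynomials. One expands the count in the Wiener Chaos, bounds all the components at once by Arcones' inequality \cite{arcones}, and controls an exceptional region by Rice Formula. Here the components of orders $1$, $2$ and $3$ vanish. A version of Arcones' inequality for large discs then shows that the lines of size $s$ contribute at most about $n^2\,\Esp M(s)^2/s$ to the variance.

For Theorem \ref{long}, suppose that $m$ nodal lines cross a square with a probability that is not too small. By Talagrand's transport inequality \cite{tal}, a typical $f$ is within about $s^{-1/2}$ of a function with such crossings. A perturbation of this size changes the sign of $s^{3/2}$ saddles, but we show that only about $s$ of them matter. Thus a typical $f$ has $m$ crossings up to $s$ defects, in both directions, and this forces $m^2\lesssim s$.

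The saddles are encoded by a graph of degree four, as in \cite{bs,ns20}. Our bound on those that matter is an analogue of the correlation length inequality of Chayes, Chayes, Fisher \& Spencer \cite{ccfs}. It uses the argument of Aizenman, Kesten \& Newman \cite{akn}, in the form of Hutchcroft's two-ghost inequality \cite{hut}. By planarity, only a bounded number of saddles have to be nearly independent at a time.

Section 2 contains the proofs of the two theorems, one in each subsection. The lemmas are proved in Section 3, and a notation table closes the article.

\section{Proof}

\subsection{Expansion into the Chaos.}

Throughout, $n$ is large and $L=\log n$. We write $a\lesssim b$ for $a\le Cb$, with $C$ independent of $n$ and $s$. A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$. The closed disc of center $x$ and radius $r$ is $D(x,r)$. We fix a maximal $\frac12$-separated subset of $S$. The discs of radius $1$ around its points are the \emph{cells}, and the circles of radius $10$ around them are the \emph{net circles}.

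\medskip
\noindent{\bf The Gaussian space:}
Let $\Hb$ be the space of harmonics of degree $n$, with reproducing kernel $K$. Then $f$ is a standard Gaussian vector of $\Hb$ and $\int_Sh^2\asymp n\|h\|^2$. For a unit vector $e$, let $A_e$ be the self-adjoint generator of the rotations about $e$, acting on the complexification of $\Hb$. It depends linearly on $e$, satisfies $[A_e,A_{e'}]=iA_{e\times e'}$, and has unit eigenvectors $Y^e_m$ with eigenvalues $m=-n,\dots,n$. For $x\in S$ we write $A_x,Y^x_m$ when $e=x/\nu$. Then $Y_0^x=K(x,\cdot)$. Let $P_{x,r}$ be the projection on the span of the $Y^x_m$ with $|m|\le r$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item Let $x,y$ make an angle $\alpha$ and put $t=n\sin\alpha$. Then $|\langle Y_m^x,Y_k^y\rangle|\lesssim t^{-1/2}$ for $|m|,|k|\le t/10$. Hence $\|P_{x,r}P_{y,r}\|\lesssim rt^{-1/2}$ for $r\ge1$, and $|\nabla_y^jK(x,y)|\lesssim(1+d(x,y))^{-1/2}$ for $j\le2$ and $d(x,y)\le\nu$.
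\item In normal coordinates every $h\in\Hb$ is entire, with $|h(u)|\le e^{|u_1|+|u_2|}\|h\|$. For $r\ge100$, the $C^3$ norm of $h-P_{x,r}h$ on $D(x,r/25)$ is $O(e^{-r}\|h\|)$.
\item The event $\|f\|_{C^3}>L$ has negligible probability. Each of the following holds with probability at least $1-n^{-17}$: $|f|+|\nabla f|\ge n^{-20}$ everywhere; for given $\|z\|\le n$ and $\eta\in[n^{-40},1]$, the function $z+\eta f$ has $O(L)$ zeros on every net circle.
\item For $h\in\Hb$ and $1\le r\le r'\le\nu$,
\[
\frac1r\int_{D(x,r)}h^2\lesssim\frac1{r'}\int_{D(x,r')}h^2\lesssim\|h\|^2 .
\]
\item If $\ell=d(x,y)$ stays bounded, the density of $(f(x),\nabla f(x),f(y),\nabla f(y))$ is $O(\ell^{-5})$. The value, the gradient and the trace-free Hessian at one point have a bounded joint density.
\end{enumerate}
\end{lemma}

The next lemma plays the role of Arcones' inequality. The bound on $\|P_{x,r}P_{y,r}\|$ alone would give $r^4$ in place of $r^3$. The gain comes from the rotations about $x$.

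\begin{lemma}\label{arcones}
Let $r\ge1$ and let $\Phi_x(f)$, $x\in S$, be bounded measurable functions of $P_{x,r}f$ such that $\Phi_{gx}(f\circ g^{-1})=\Phi_x(f)$ for every rotation $g$. The projection of $\int_S\Phi_x\,dx$ on the sum of the chaoses of order $q\ge4$ has variance $O(n^2r^3L\,\Esp\Phi_x^2)$.
\end{lemma}

We shall often compare $Z(F)$ with $Z(F+g)$ by means of the flow
\begin{equation}\label{flow}
\dot x=-g\,\nabla F_t/|\nabla F_t|^2,\qquad F_t=F+tg,\quad 0\le t\le1,
\end{equation}
along which $F_t(x(t))$ is constant.

\begin{proof}[Proof of Theorem \ref{main}, given Theorem \ref{long}]
Since $N(-f)=N(f)$, the odd chaotic components of $N$ vanish. The second component is invariant under rotations, so by Schur's lemma it is a multiple of $\|f\|^2-(2n+1)$. It vanishes because $N(f)$ is independent of $\|f\|$. Thus $N-\Esp N$ is the projection of $N$ on the chaoses of order $q\ge4$.

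Let $s$ run over the numbers $2^iL^2\le 8n$, $i\ge0$. Let $(\psi_s)$ be the piecewise linear partition of unity on $[0,\pi\nu]$ with $\psi_s$ supported in $[s/2,2s]$, except that $\psi_{L^2}=1$ on $[0,L^2]$. Summing over the nodal lines $\gamma$, put
\[
\Phi_{s,x}(f)=\sum_\gamma\psi_s(\operatorname{diam}\gamma)\,\frac{(s-d(x,\gamma))_+}{\int_S(s-d(y,\gamma))_+\,dy},
\qquad\text{so that}\qquad N(f)-1=\sum_s\int_S\Phi_{s,x}\,dx .
\]
For $s>L^2$ we have $\Phi_{s,x}\lesssim s^{-2}M(s)$. For $s=L^2$ we have $\Phi_{s,x}\lesssim1$, because nodal domains have area bounded below by the Faber--Krahn inequality. By Theorem \ref{long}, $\Esp\Phi_{s,x}^2\lesssim n^\eps s^{-3}$ in both cases.

Only lines contained in $D(x,3s)$ contribute to $\Phi_{s,x}$. Take $r=100s$. By Parts 2 and 3 of Lemma \ref{basic}, outside an event of probability $2n^{-17}$ the flow \eqref{flow} matches these lines with those of $P_{x,r}f$, and moves them by a negligible distance. Moreover $\Phi_{s,x}\lesssim n^2$ by Courant's theorem. Hence $\Phi_{s,x}(f)-\Phi_{s,x}(P_{x,r}f)$ has $L^2$ norm at most $n^{-6}$. By Lemma \ref{arcones}, the projection of $\int\Phi_{s,x}dx$ has variance $O(n^{2+\eps}L)$. There are $O(L)$ values of $s$ and $\eps$ is arbitrary, so the theorem follows.
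\end{proof}

\subsection{Counting the long nodal lines.}

We now prove Theorem \ref{long}. By a covering argument we may assume $L\le s\le n/L^3$. Let $o$ be the center of the given disc, and put $R=sL^2$, $D=D(o,R)$ and $aD=D(o,aR)$.

Fix a small $\delta>0$. The constants $p,k_0,\kappa,d_0$ below are chosen in this order and depend only on $\delta$. Implicit constants may depend on all of them.

\medskip
\noindent{\bf Symmetric quadrilaterals:}
A \emph{square} is a topological quadrilateral $Q\subset\frac12D$, bounded by four circular arcs of length $O(R)$, which is preserved by a reflection of $S$ exchanging its two pairs of opposite sides. A \emph{crossing} is an arc in $Q$ joining the two sides of a distinguished pair.

\begin{lemma}\label{squares}
There are $O(L^7)$ deterministic squares, with distinguished sides at distance at least $cs$ from each other, such that every line counted by $M(s)$ contains a crossing of one of them.
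\end{lemma}

\noindent{\bf Diagrams:}
A \emph{diagram} is a finite $4$-regular plane multigraph from which some edges have been erased. Its vertices are \emph{hubs} and its remaining edges are \emph{arcs}. Each hub keeps its four \emph{ends}, and the ends of erased edges are \emph{loose}. We write $|\G|$ for the number of hubs of $\G$.

A hub can be \emph{resolved} in two ways, by removing it and joining its ends in adjacent pairs. Arcs are then concatenated, and closed curves without hubs are discarded. A chain that contains an erased edge is erased.

Let $p$ be a small power of $1/2$ and $J=3p^{-4}$. A \emph{pocket} is a set of at most $J$ hubs whose ends, with at most two exceptions, are joined among themselves by arcs. The number of exceptions is even, so the connected components of a pocket are pockets. All the ways of resolving a pocket give the same diagram. If some hubs of the diagram are resolved, what remains of a pocket is still a pocket. Hence we can define the \emph{pruned} diagram $\Pi\G$ by resolving, in any way, all the hubs that lie in pockets of $\G$.

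Suppose that $\G'$ and $\G$ share some hubs. We write $\G'\preceq\G$ if the other hubs of $\G$ can be resolved so that every resulting arc is an arc of $\G'$. The shared part of a pocket of $\G$ is then a pocket of $\G'$. Resolving the pruned hubs in the same way on both sides, we get by induction
\begin{equation}\label{mono}
\G'\preceq\G\ \Longrightarrow\ \Pi^k\G'\preceq\Pi^k\G,\ \text{ and every hub of $\Pi^k\G'$ that belongs to $\G$ belongs to $\Pi^k\G$.}
\end{equation}
The same resolution witnesses all these relations.

Consider the following experiment. Independently, each hub is declared \emph{free} with probability $p$, and otherwise is resolved by a fair coin. A hub \emph{survives} if it is free and lies in no pocket of the resulting diagram. The \emph{ball} of a hub $e$ consists of the hubs within $k_0$ arcs of $e$ and the arcs between them. Erasing arcs can only help survival. Let $\pi(e)$ be the probability that $e$ survives in its ball.

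\begin{lemma}\label{perco}
If $p$ is small enough and $k_0$ is large enough, every diagram $\G$ with $b$ loose ends satisfies
\[
\sum_e\pi(e)\le\tfrac1{10}(p/4)^{2-\delta}|\G|+Cb .
\]
\end{lemma}

\noindent{\bf Windows:}
Let $h\in\Hb$ and $\eta\in[n^{-40},1]$. We dominate the perturbation $h$ by the function $\tau>0$ given by
\begin{equation}\label{tau}
\tau(y)^2=(\eta/n)^2+C_0\int_{20D}h(x)^2(1+d(x,y))^{2\delta-2}\,dx .
\end{equation}

\begin{lemma}\label{window}
For a suitable $C_0$, on $2D$ we have $|h|+|\nabla h|+|\nabla^2h|\le\tau/2$, the function $\log\tau$ is $1$-Lipschitz, and $\tau(x)\lesssim(1+d(x,y))^{1/2-\delta}\tau(y)$.
\end{lemma}

For $\theta\in[1,n^2]$ the \emph{window} is the function $w=\theta\tau$. Let $F\in\Hb$ have a regular zero set and satisfy $\|F\|_{C^3}\le3L$. A point $x\in2D$ is \emph{$\theta$-singular} if
\[
|F(x)|\le w(x),\qquad|\nabla F(x)|\le w(x)^{2/3}.
\]
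It is \emph{simple} if, in addition, $|\nabla^2F(x)|\ge w(x)^{3/10}$ and every $\theta$-singular point of $D(x,d_0)$ lies in $D(x,w(x)^{1/3})$. The \emph{bad set} is
\begin{equation}\label{bad}
\B(F,\theta)=(S\setminus D)\cup\{w\ge\eta n^{-\delta}\}\cup\{\text{$\theta$-singular points that are not simple}\}.
\end{equation}
Let $\beta(\theta)$ be the number of cells that meet $\B(F,\theta)\cap D$. Put $\beta^*=\sum\theta^{-2}\beta(\theta)$, the sum being over dyadic $\theta\in[1,n^2]$.

Let $x$ be singular, with $w\lesssim n^{-\delta}$ and $\lambda=|\nabla^2F(x)|\ge w^{3/10}$. The trace of the Hessian is $-F(x)$, so its eigenvalues are $\pm\lambda(1+o(1))$. On $D(x,\lambda/L^2)$ the Hessian varies by $O(\lambda/L)$. Hence this disc contains a unique critical point $x^*$, which is a saddle, and
\begin{equation}\label{gap}
|F(x^*)-F(x)|\lesssim w^{31/30},\qquad d(y,x^*)\lesssim w^{11/30}\ \text{ for every singular $y\in D(x,\lambda/L^2)$.}
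\end{equation}
Since $3/10<1/3<11/30$, simplicity is a robust property, in the following sense.

\begin{itemize}
\item[$(*)$] Let $1+\kappa\le\theta/\theta'\lesssim1$ and $|\nabla^2(F'-F)|\lesssim w$. If $x\in\B(F',\theta')$, and the $\theta'$-singular points of $F'$ in $D(x,d_0)$ are $\theta$-singular for $F$, then $x\in\B(F,\theta)$.
\end{itemize}
In the same way, $\B(F,\theta)$ increases with $\theta$.

\medskip
\noindent{\bf The diagram of a function:}
The hubs of $\G(F,\theta)$ are the saddles $x^*$ attached to the singular points outside $\B(F,\theta)$. They are at mutual distance at least $d_0/2$. We identify each hub with the disc of radius $|\nabla^2F(x^*)|/L^3$ around it. On the boundary of this disc $F$ has exactly four zeros, which are the ends. This description persists under perturbations of size $O(w)$ in $C^2$, and the sign of the critical value tells how the zero set resolves the hub.

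The edges of $\G(F,\theta)$ are the pieces of $Z(F)$ that join ends outside the hubs. We erase those that come within distance $1+(\log\theta)/L$ of $\B(F,\theta)$.

\begin{lemma}\label{deform}
Let $F$ and $F'=F+g$ be as above, with $|g|+|\nabla g|+|\nabla^2g|\lesssim w$ on $2D$, and let $1+\kappa\le\theta/\theta'\lesssim1$. Assume that $\B(F',\theta')\subset\B(F,\theta)$. Assume also that, for $0\le t\le1$, every $\theta'$-singular point of $F+tg$ lies in $\B(F,\theta)$ or within $w^{1/3}$ of the center of a hub of $\G(F,\theta)$. Then $\G(F',\theta')\preceq\G(F,\theta)$, the resolution being given by the signs of the critical values of $F'$. The hubs of $\G(F',\theta')$ that are not shared lie within distance $1$ of $\B(F,\theta)$.
\end{lemma}

\noindent{\bf Renormalization:}
The next proposition bounds the number of saddles that matter for the perturbation $h$. All counts are set to zero when $\|F\|_{C^3}>3L$.

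\begin{proposition}\label{renorm}
Let $z,h\in\Hb$ be deterministic, with $\|z\|_{C^3}\le L$. Let $F=z+\eta\xi$, where $\xi$ is a copy of $f$. For some $k_*\le L$ depending only on $n$ and $\delta$,
\[
\Esp\,|\Pi^{k_*}\G(F,1)|\le n^{2\delta}(R+\Esp\beta^*).
\]
\end{proposition}

\begin{proof}
Put $\theta_k=(p/4)^{k-k_*}$, with $k_*$ such that $\theta_0\asymp n$, and $N_k(\theta)=\Esp|\Pi^k\G(F,\theta)|$. Let $b=L(R+\Esp\beta(C_1\theta_k))$, where $C_1$ is a large constant. We claim that for $k<k_*$
\begin{equation}\label{rec}
N_{k+1}(\theta_{k+1})\le(p/4)^{2-\delta}N_k(\theta_k)+Cb .
\end{equation}
Since $N_0(\theta_0)\lesssim R^2$, iterating \eqref{rec} proves the proposition.

An edge that meets a cell either crosses the corresponding net circle or ends at a hub inside it. By Part 3 of Lemma \ref{basic}, each diagram $\G(F,\theta)$ with $\theta\le\theta_k$ has therefore $O(b)$ loose ends on average. It also has on average $O(b)$ hubs within distance $3d_0$ of $\B(F,C_1\theta_k)$.

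\emph{Step 1: choice of the window.} Write $\theta^\pm=(1+\kappa)^{\pm1}\theta$. By telescoping, there is $\theta$ with $\theta_k/2\le\theta^-$, $\theta^+\le\theta_k$ and
\[
N_k(\theta^+)-N_k(\theta^-)\le4\kappa N_k(\theta_k).
\]
Let $\G,\G^+,\G^-$ be the diagrams of $F$ at $\theta,\theta^+,\theta^-$, each pruned $k$ times, and let $w=\theta\tau$. Lemma \ref{deform} with $g=0$, together with \eqref{mono}, gives three facts.

First, $\Esp|\G|\le N_k(\theta_k)+Cb$. Second, on average at most $4\kappa N_k(\theta_k)+Cb$ hubs of $\G^+$ are not in $\G^-$. For the third fact, declare a hub of $\G$ free if its critical value lies in $[-pw,pw]$, and resolve the other hubs by their signs. Then $N_{k+1}(\theta_{k+1})$ is at most the expected number of surviving hubs of $\G$, plus $Cb$.

Call a hub $e$ of $\G$ \emph{stable} if it belongs to $\G^+$ and if every hub within $k_0+1$ arcs of $e$ in $\G^+$ has no loose end, belongs to $\G^-$, and is at distance more than $3d_0$ from $\B(F,C_1\theta)$. For $\kappa$ small, the expected number of unstable hubs is at most $\frac12(p/4)^{2-\delta}N_k(\theta_k)+Cb$.

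\emph{Step 2: moving the critical values in a ball.} Suppose that $\|\xi\|_{C^3}\le L$ and that $e$ is stable. Let $x_1,\dots,x_a$ be the hubs of its ball, so that $a\le4^{k_0+1}$. Put $\varrho=w^{3/5}$ and take points $y_i$ with $d(x_i,y_i)\le(1-\kappa)\varrho(y_i)$. Then $F(y_i)=F(x_i)+o(w)$.

Given numbers $X_i'$ with $|X_i'|\le(1-\kappa)w(y_i)$, let $F'=F+g$, where $g=\sum_jc_jK(y_j,\cdot)$ is chosen so that $F'(y_i)=X'_i$. By Lemmas \ref{basic} and \ref{window},
\[
w(y_j)\,|\nabla_y^lK(y_j,y)|\lesssim(1+d(y_j,y))^{-\delta}\,w(y),\qquad l\le2,\ y\in2D,
\]
with a constant independent of $d_0$. For $d_0$ large, the matrix with entries $K(y_i,y_j)w(y_j)/w(y_i)$ is thus close to the identity, and $|c_j|\le5w(y_j)$. Hence $|g|+|\nabla g|+|\nabla^2g|$ is $O(w)$ on $2D$, and is at most $\kappa^2w$ at distance more than $d_0/2$ from the $x_i$.

For $C_1$ large, every $\theta^+$-singular point of $F+tg$ is $C_1\theta$-singular for $F$. By stability and \eqref{gap}, those in $D(x_i,d_0)$ lie within $O(w^{11/30})$ of $x_i$. By $(*)$, the set $\B(F',\theta)$ lies in $\B(F,C_1\theta)$, hence at distance more than $3d_0$ from the $x_i$. In that region $g$ is small, and a second use of $(*)$ gives
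\[
\B(F,\theta^-)\subset\B(F',\theta)\subset\B(F,\theta^+).
\]
The saddle $x_i$ moves by $O(w^{7/10})=o(\varrho)$ and its new value is $X'_i+o(w)$, so it is a hub of $\G(F',\theta)$. Lemma \ref{deform} now applies twice, and \eqref{mono} gives
\[
\G^-\preceq\Pi^k\G(F',\theta)\preceq\G^+ .
\]
By the first relation, all the hubs near $e$ in $\G^+$ belong to the middle diagram. By the second, so do the arcs between them. Therefore the ball of $e$ is the same for $F'$ as for $F$.

\emph{Step 3: comparison with the independent experiment.} Consider balls whose hubs are numbered. The \emph{type} of such a ball records its root, its arcs, and the resolution of each hub that corresponds to a positive value. There are finitely many types, and $\pi(e)$ depends only on the type. Fix a type, with survival probability $\pi$, and fix $y=(y_1,\dots,y_a)$. Define two events.
\begin{itemize}
\item $E_2$: the diagram $\G$ has a ball of this type with $d(x_i,y_i)\le\varrho(y_i)$ for all $i$.
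\item $E_1$: the same holds with $(1-\kappa)\varrho$, the root is stable and survives, and $\|\xi\|_{C^3}\le L$.
\end{itemize}
Let $X=(F(y_i))_{i\le a}$. If $E_1$ is not empty then $|z(y_i)|\le2\eta L$ and $w(y_i)\lesssim\eta n^{-\delta}$, while the covariance of $X$ is close to $\eta^2I$. Thus the density of $X$ is constant up to a factor $1+o(1)$ on $\prod_i[-2w(y_i),2w(y_i)]$.

On $E_1$ the root survives in its ball. This confines $X$ to a deterministic set of volume at most $(1+o(1))\,\pi\prod_i2w(y_i)$. Now condition on the component of $\xi$ orthogonal to the $K(y_i,\cdot)$, which is independent of $X$. By Step 2, if $E_1$ holds for some value of $X$, then $E_2$ holds for almost every value in $\prod_i[-(1-\kappa)w(y_i),(1-\kappa)w(y_i)]$. Hence
\[
\Prob(E_1)\le(1+o(1))(1-\kappa)^{-a}\,\pi\,\Prob(E_2).
\]
Integrate against $\prod_i\varrho(y_i)^{-2}dy_i$, divide by $a!$, and sum over the types. For $\kappa$ small, the expected number of stable survivors is at most $2\,\Esp\sum_{e\in\G}\pi(e)$. Lemma \ref{perco} and Step 1 now give \eqref{rec}.
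\end{proof}

The bad set is estimated by Rice Formula. Some care is needed because $h$ will depend on $z$.

\begin{lemma}\label{rice}
Let $(z,h)$ be random and independent of $\xi$, and let $F=z+\eta\xi$. Assume that the law of $z$ has density at most $1/\varpi$ with respect to that of $\sqrt{1-\eta^2}f$, where $n^{-5}\le\varpi\le1$. Then
\[
\Esp\big[\beta^*;\ \|z\|_{C^3}\le L,\ \|h\|\le\eta n^{\delta}L\big]\le Rn^{7\delta}\varpi^{-1/2}.
\]
\end{lemma}

\noindent{\bf Crossings with defects:}
Fix a square $Q$ from Lemma \ref{squares} and an integer $m\ge1$. A \emph{$(B,\Lambda)$-system} for $F$ is a family of $m$ disjoint crossings of $Q$, contained in the union of $Z(F)$ and at most $B$ cells, such that no cell meets more than $\Lambda$ of them.

\begin{lemma}\label{transfer}
Let $\|F\|_{C^3}\le3L$. Suppose that $F$ and $F-h$ have regular zero sets and $O(L)$ zeros on every net circle. If $F$ has a $(B,\Lambda)$-system, then $F-h$ has a $(B',\Lambda')$-system with
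\[
B'\lesssim L^2(B+R+\beta^*)+|\Pi^{k_*}\G(F,1)|,\qquad\Lambda'\lesssim\Lambda+L .
\]
If $|F|+|\nabla F|\ge n^{-20}$ everywhere and $\|h\|\le n^{-25}$, one can take $B'\lesssim B+R$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{long}]
Let $\mathcal A$ be the set of functions whose zero set contains $m$ disjoint crossings of $Q$, and let $\varpi=\Prob(f\in\mathcal A)$. We show that
\begin{equation}\label{tail}
\varpi\le n^{20\delta}s^2m^{-4}.
\end{equation}
Almost surely $f$ has at most $2n$ zeros on a given circle, so only $m\le2n$ matters. Thus \eqref{tail} and Lemma \ref{squares} imply the theorem, and we may assume $\varpi\ge n^{-5}$.

Let $I=\lceil30/\delta\rceil$ and $\eta_j=n^{-j\delta}$. Put $a_j^2=\eta_{j-1}^2-\eta_j^2$ for $1\le j\le I$, and $a_{I+1}=\eta_I$. Let $\xi_1,\dots,\xi_{I+1}$ be independent copies of $f$, and let $\mu$ be their joint law conditioned on $\sum_ja_j\xi_j\in\mathcal A$.

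We use Talagrand's inequality in its triangular form \cite{tal,bkm}: the increasing triangular map that sends the standard Gaussian measure to $\mu$ has mean square displacement at most twice the relative entropy of $\mu$. It provides vectors $v_j$, each a function of $\xi_1,\dots,\xi_j$, such that
\[
(\xi_j+v_j)_j\sim\mu,\qquad\Esp\sum_j\|v_j\|^2\le2\log(1/\varpi)\le10L .
\]
Set
\[
h_j=a_jv_j,\qquad z_j=\sum_{i\le j}a_i(\xi_i+v_i),\qquad F_j=z_j+\sum_{i>j}a_i\xi_i .
\]
Then $F_0$ has the law of $f$, $F_{I+1}\in\mathcal A$, and $F_{j-1}=F_j-h_j$. For $1\le j\le I$ we have $F_j=z_j+\eta_j\xi$ with $\xi$ independent of $(z_j,h_j)$, and $z_j$ satisfies the hypothesis of Lemma \ref{rice}.

With probability $1-o(1)$, all the $\|v_j\|$ and $\|z_j\|_{C^3}$ are at most $L$. By Part 3 of Lemma \ref{basic}, with probability $1-o(1)$ every pair $(F_j,h_j)$ satisfies the regularity assumptions of Lemma \ref{transfer}, and $(F_{I+1},h_{I+1})$ satisfies its last hypothesis as well. For $j\le I$, build the windows from $(h_j,\eta_j)$. By Proposition \ref{renorm}, Lemma \ref{rice} and Markov's inequality, with probability $1-o(1)$ we have
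\[
\beta^*+|\Pi^{k_*}\G(F_j,1)|\le LRn^{9\delta}\varpi^{-1/2},\qquad 1\le j\le I.
\]
The function $F_{I+1}$ has a $(0,CL)$-system. We apply Lemma \ref{transfer} a total of $I+1$ times. With probability $1-o(1)$, the function $F_0$ has a $(B,CL)$-system with $B=L^{C}sn^{9\delta}\varpi^{-1/2}$.

The law of $f$ is invariant under the reflection of $Q$. So some function with a regular zero set has such a system for each of the two pairs of sides. Let $X$ be the union of the cells of both systems and of the cells that meet $\partial Q$.

A crossing $\gamma$ of the first system meets every crossing $\gamma'$ of the second. They must meet in $X$. Indeed, outside $X$ both follow the smooth zero set, so otherwise $\gamma\cap\gamma'$ would be open and closed in $\gamma$, and would contain the endpoints of $\gamma$. Each cell accounts for $O(L^2)$ pairs $(\gamma,\gamma')$. Therefore $m^2\lesssim L^2(B+R)$, which gives \eqref{tail}.
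\end{proof}

\section{Proofs of the Lemmas}

\begin{proof}[Proof of Lemma \ref{basic}]
1. We may assume $t\ge100$. Write $A_y=\cos\alpha\,A_x+\sin\alpha\,A_e$ with $e\perp x$. With suitable phases, the numbers $v_m=\langle Y^y_k,Y^x_m\rangle$ are real and satisfy
\[
a_mv_{m+1}+a_{m-1}v_{m-1}=b_mv_m,\qquad a_m=\sqrt{1-\frac{m(m+1)}{\nu^2}},\quad b_m=\frac{2(k-m\cos\alpha)}{\nu\sin\alpha}.
\]
For $|m|\le t/5$ we have $a_m\ge0.9$ and $|b_m|\le0.6$, and consecutive coefficients differ by $O(1/t)$. The quantity $a_m(v_m^2+v_{m+1}^2)-b_mv_mv_{m+1}$ would be conserved if the coefficients were constant. It is comparable to $v_m^2+v_{m+1}^2$ and changes by a factor $1+O(1/t)$ at each step. So its values in this range are all comparable, and $\sum v_m^2=1$ gives $v_m^2\lesssim1/t$. The bound on $\|P_{x,r}P_{y,r}\|$ follows from the Hilbert--Schmidt norm when $t\ge10r$, and is trivial otherwise.

In normal coordinates $u$ at $y$, the kernel at the point $u$ is
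\begin{equation}\label{expo}
\exp\big(i(u_1A_{e_1}+u_2A_{e_2})/\nu\big)Y_0^y
\end{equation}
for suitable orthonormal $e_1,e_2\perp y$. The operators $A_{e_j}/\nu$ are contractions, and are tridiagonal in the basis $(Y^y_m)$. This gives the bound on the derivatives of $K$.

2. The first claim is clear from \eqref{expo}. Expanding the exponential gives $|Y^x_m(u)|\le\sum_{l\ge|m|}|u|^l/l!\le e^{-|m|}$ for $|u|\le|m|/20$. Elliptic estimates give the derivatives.

3. The first claim follows from Gaussian concentration on each cell. Suppose $\|f\|_{C^3}\le L$ and $|f|+|\nabla f|\le a$ at some point. Then $|f|+|\nabla f|\lesssim a$ on a disc of radius $a/L$. The set where this holds has expected area $O(n^2a^3)$, so the probability is $O(n^2L^2a)$. Finally, outside an event of probability $O(n^{-58})$, we have $\|z+\eta f\|\le2n$ and $|z+\eta f|\ge n^{-100}$ at a chosen point of each net circle. Part 2 and Jensen's formula in the angular variable bound the number of zeros.

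4. The tensor $dh\otimes dh-\frac12(|\nabla h|^2-h^2)\,\mathrm{Id}$ is divergence free, and $|\nabla h|^2-h^2=\frac12\Delta h^2$. Hence, for every vector field $V$,
\[
\int\nabla V(\nabla h,\nabla h)=\frac14\int h^2\,\Delta\operatorname{div}V .
\]
Let $r\le r'/8$ and $\rho=d(x,\cdot)$. Take $V=\rho(r^2+\rho^2)^{-1/2}\chi(\rho/r')\,\partial_\rho$, where the cutoff $\chi$ equals $1$ on $[0,\frac14]$ and $0$ beyond $\frac12$. Then
\[
\nabla V\ge\frac cr\mathbf 1_{\rho\le2r}-\frac C{r'}\mathbf 1_{\rho\le r'/2},\qquad|\Delta\operatorname{div}V|\lesssim(r+\rho)^{-3}.
\]
Put $\mu(r)=r^{-1}\int_{D(x,r)}h^2$. We compare $|\nabla h|^2$ with $h^2$ by integrating $\frac12\Delta h^2$ against cutoffs, and obtain
\[
\mu(r)\lesssim\mu(r')+r^{-2}\sup_{r\le t\le r'}\mu(t).
\]
The last term is absorbed when $r$ exceeds a constant, and the remaining ranges of $r$ follow trivially. The second inequality is the comparison with $\mu(\nu)\lesssim\|h\|^2$.

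5. Along the geodesic from $x$ to $y$, take the divided differences of $f$ at the nodes $x,x,y,y$, and those of its normal derivative at $x,y$. This change of variables has Jacobian $\ell^{-5}$. The kernel $K$ converges locally, with all its derivatives, to that of the plane wave, whose spectral measure is uniform on the unit circle. By compactness it suffices to check non-degeneracy for the plane wave. For $\ell>0$ this is the linear independence, on the circle, of $1,\zeta_1,\zeta_2$ and their products with $e^{i\ell\zeta_1}$. For $\ell=0$ it is that of $1,\zeta_1,\zeta_1^2,\zeta_1^3,\zeta_2,\zeta_1\zeta_2$. The last claim is proved in the same way.
\end{proof}

\begin{proof}[Proof of Lemma \ref{arcones}]
The claim is trivial if $r^3\ge n^2$, so assume the contrary. Let $\varphi_x$ be the kernel of order $q\ge4$ of $\Phi_x$. Each of its tensor factors lies in the range of $P_{x,r}$. Write $\varphi_x=\sum_{|m|\le r}Y_m^x\otimes\varphi_{x,m}$. Since $\varphi_x$ is invariant under the rotations about $x$, the tensors $\varphi_{x,m}$ have distinct weights $-m$ and are orthogonal.

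Let $t=n\sin\alpha$ as before, $\sigma=\max(r,\sqrt t)$ and $T=P_{x,r}P_{y,r}$. We claim that
\begin{equation}\label{cov}
|\langle\varphi_x,\varphi_y\rangle|\lesssim\frac\sigma t\,\|T\|^{q-1}\|\varphi_x\|^2 .
\end{equation}
We may assume $\sigma\le t$. We may also assume $\alpha\le\pi/2$, since $y$ and $-y$ define the same projection and the same rotations.

Let $U=A_x/\sigma$, $V=A_y/\sigma$ and $W=(1+i(V-U))^{-1}$ act on the first tensor factor. The commutator $[U,V]$ has norm $t/\sigma^2\le1$, and its commutators with $U$ and $V$ also have norm at most $1$. Moreover $V-U=2\sin(\alpha/2)A_e/\sigma$, where $e$ makes angles in $[\pi/4,3\pi/4]$ with $x$ and $y$. Expanding in the basis $(Y_k^e)$ and using Part 1 of Lemma \ref{basic}, we get for $|m|\le r$
\[
\|WY_m^x\|^2+\|WY^y_m\|^2\lesssim\frac1n\sum_k\frac1{1+(kt/n\sigma)^2}+\frac{\sigma^2}{t^2}\lesssim\frac\sigma t .
\]
By orthogonality, $\|WU^j\varphi_x\|^2\lesssim(\sigma/t)\|\varphi_x\|^2$ for $j\le2$. Put $a=W\varphi_x$ and $b=(W\otimes T^{\otimes(q-1)})\varphi_y$. The identity $UW=WU-iW[U,V]W$, used twice, and its analogue for $V$ give
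\[
\|U^ja\|\lesssim\sqrt{\sigma/t}\,\|\varphi_x\|,\qquad\|V^jb\|\lesssim\sqrt{\sigma/t}\,\|T\|^{q-1}\|\varphi_x\|,\qquad j\le2 .
\]
Now \eqref{cov} follows from
\[
\langle\varphi_x,\varphi_y\rangle=\langle(1+(V-U)^2)a,b\rangle=\langle a,b\rangle+\langle U^2a,b\rangle+\langle a,V^2b\rangle-2\langle Ua,Vb\rangle-\langle[U,V]a,b\rangle .
\]
Since $q\ge4$, the factor of $\|\varphi_x\|^2$ in \eqref{cov} is $O(\min(r/t,\,r^3/t^2))$. Its integral in $y$ is $O(r^3L)$. Multiply by $q!$, sum over $q$, and integrate in $x$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{squares}]
A line counted by $M(s)$ contains an arc $\gamma\subset D(o,3s)$ of diameter at least $s/2$. By Crofton's formula its length is $O(n^2)$. Let $2U(\gamma)$ be its diameter in $\mathbb R^3$. Call a unit vector $e$ \emph{balanced} if the range of $\langle\cdot,e\rangle$ on $\gamma$ is a symmetric interval. The midpoint of this range is an odd continuous function of $e$.

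Take two points of $\gamma$ that realize its diameter. The plane they span contains a balanced vector $e_2$, and its range must be $[-U,U]$. Next, split $\gamma$ into two halves of equal length. By the Borsuk--Ulam theorem some $e_1$ is balanced for both halves. Then $|\langle\cdot,e_1\rangle|$ is bounded on $\gamma$ by the larger of the values of $U$ on the halves.

If this value exceeds $(1-1/L)U(\gamma)$, replace $\gamma$ by that half and repeat. The process stops within $3L$ steps, since otherwise the length would fall below the diameter. We obtain an arc with $U\ge cs$ on which $|\langle\cdot,e_1\rangle|\le(1-1/L)U$, while $\langle\cdot,e_2\rangle$ takes both values $\pm U$.

Both forms are $O(s)$ on $D(o,3s)$, and they belong to a space of dimension $3$. We can therefore replace $e_1,e_2$ by members of a fixed set of $O(L^3)$ unit vectors, with error at most $U/10L$ on this disc. We then choose, among $O(L)$ fixed values, a number $u$ with $|u-(1-1/2L)U|\le U/10L$.

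Each of the forms $\langle\cdot,e_1\pm e_2\rangle$ varies by at least $cs/L$ on the arc, so $|e_1\pm e_2|\gtrsim1/L$. Hence $\{x\in S:|\langle x,e_1\rangle|\le u,\ |\langle x,e_2\rangle|\le u\}$ consists of two antipodal quadrilaterals of diameter $O(sL)$. The reflection that exchanges $e_1$ and $e_2$ preserves each of them, and our arc crosses the one near $o$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{perco}]
\emph{Two large clusters.} Let $G$ be a finite multigraph with $N$ edges. Independently, let each edge be open, closed or free with probabilities $q,q,p$, where $q=(1-p)/2$. Let $C_u$ be the open cluster of the vertex $u$. The \emph{size} $|C|$ of a vertex set is the number of edges that touch it. For $e=uv$, let $\alpha_e(j)$ be the probability that, when $e$ is closed, $C_u\ne C_v$ and both have size at least $j$. Following \cite{akn,hut}, we show that
\begin{equation}\label{akn}
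\sum_e\alpha_e(j)\le CNj^{-1/2}.
\end{equation}
Put $\chi_e=-1/q$ if $e$ is open and $\chi_e=1/(1-q)$ otherwise. Let $\phi(t)=\min(t/j,1)$, and consider
\[
\Sigma=\sum_C\phi(|C|)\sum_{e\text{ touching }C}\chi_e ,
\]
where $C$ runs over the open clusters. Averaging over the state of $e$ shows that this edge contributes
\[
\Esp\big[\phi(|C_u|)+\phi(|C_v|)-\phi(|C_u\cup C_v|);\ C_u\neq C_v\ \big|\ e\text{ closed}\big]
\]
to $\Esp\Sigma$. This is at least $\alpha_e(j)$, because $\phi$ is increasing and subadditive. On the other hand, when a cluster is explored edge by edge, the partial sums of the $\chi_e$ form a centered random walk $(S_t)$ with bounded steps. Sharing each term of $\Sigma$ among the half-edges at its cluster gives $\Esp\Sigma\le2N\,\Esp\sup_t|S_t|/\max(t,j)$. Doob's inequality on dyadic blocks gives \eqref{akn}.

\emph{Heavy edges.} Let $j_1=p^{-2}$. Call $e=uv$ \emph{heavy} if it is free, if $C_u\ne C_v$, if the cluster of $u$ formed by the open and free edges of $G\setminus C_v$ has size at least $j_1$, and if the same holds with $u$ and $v$ exchanged. By \eqref{akn}, on average $O(p^2N)$ heavy edges have $|C_u|,|C_v|\ge j_1$.

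For the others we may assume $j/2\le|C_u|<j$ and $|C_v|\ge j/2$, for some dyadic $j\le j_1$. Condition on $e$ being free and on $C_v$, with $u\notin C_v$. Let $a$ be the probability that the open cluster of $u$ in $G\setminus C_v$ has size at least $j$. Let $a'$ be the same probability for open and free edges. The event we consider has probability at most $a'-a$.

An exploration decides whether the size is at least $j$ after at most $j$ queries. Let $\mathcal L$ be the likelihood ratio of $j$ Bernoulli variables of parameter $q+p$ against parameter $q$. Since $p^2j\le1$, H\"older's inequality gives
\[
a'-a\le\|\mathcal L-1\|_r\,a^{1-1/r}\le C_r\,p\sqrt j\,a^{1-1/r}.
\]
Also $\Esp[a;\ u\notin C_v,\ |C_v|\ge j/2]\le\alpha_e(j/2)$. By \eqref{akn} and Jensen's inequality, the scale $j$ contributes at most $C_r\,p^2j^{1/2r}N$. We take $r=2/\delta$ and sum over $j$. The expected number of heavy edges is at most $C'p^{2-\delta/2}N$, with $C'$ independent of $p$.

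\emph{Diagrams without loose ends.} We may assume the diagram connected. It is then the medial graph of a plane graph $G$ and of its dual $G^*$. The two resolutions of a hub correspond to opening and closing its edge. We claim that a surviving hub $e$ is heavy in $G$ or in $G^*$.

The component of $e$ in the resolved diagram is the medial graph of a connected plane graph $G'$ made of free edges. Its vertices correspond to distinct open clusters of $G$, and its faces to distinct clusters of $G^*$. Let $\Gamma$ be the block of $e$ in $G'$, where loops and bridges count as blocks. If $\Gamma$ has at least $j_1$ edges, then $e$ is heavy, because $\Gamma$ stays connected when one vertex is removed.

Otherwise $\Gamma$ has fewer than $2j_1$ corners. The rest of $G'$ hangs at these corners, and a corner is determined by its vertex and its face. Suppose that two corners carry at least $j_1$ edges each. Then $e$ is heavy in $G$ if their vertices differ, and in $G^*$ if their faces differ. If at most one corner carries $j_1$ edges or more, then $\Gamma$ together with the contents of the other corners is a pocket, so $e$ does not survive. This proves the claim.

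\emph{General diagrams.} By the theorem of Lipton \& Tarjan \cite{lt}, removing $O(N/\sqrt{k_0})$ vertices from a planar graph with $N$ vertices leaves components with at most $k_0$ vertices. So we can split $\G$ into components of at most $k_0$ hubs by erasing $O(|\G|/\sqrt{k_0})$ arcs. A hub that survives in its ball survives in its component.

Complete each component to a diagram without loose ends, by restoring all the edges and resolving all the other hubs. Suppose a hub survives before this completion but not after. Then it lies in a connected pocket that uses a restored edge, and there are at most $4^{J+1}$ such hubs for each loose end. Therefore
\[
\sum_e\pi(e)\le2C'p^{2-\delta/2}|\G|+4^{J+1}\big(b+C|\G|/\sqrt{k_0}\big).
\]
It remains to choose $p$ and then $k_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{window}]
The first claim is an interior elliptic estimate, and the second is clear. Let $t=1+d(x,y)$. The part of the integral for $\tau(x)^2$ that lies outside $D(x,2t)$ is $O(\tau(y)^2)$. By Part 4 of Lemma \ref{basic}, the remaining part is at most a constant times
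\[
\sum_{r\le4t\text{ dyadic}}r^{2\delta-2}\int_{D(x,r)}h^2\lesssim\frac1t\int_{D(x,4t)}h^2\lesssim t^{1-2\delta}\,\tau(y)^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{deform}]
Start the flow \eqref{flow} on an arc of $\G(F,\theta)$. As long as it meets no $\theta'$-singular point of $F_t$, we have $|\nabla F_t|\gtrsim w^{2/3}$, so its speed is $O(w^{1/3})$. This is much smaller than the radii of the nearby hubs, and than $\kappa/L$. By hypothesis the flow therefore never meets such a point. It carries the arc to a piece of $Z(F')$ that joins the same ends.

Hubs have radius $O(L^{-2})$. So this piece and the hubs at its ends stay at distance more than $1+(\log\theta')/L$ from $\B(F',\theta')$. In each of these hubs $F'$ has a single saddle. Either this saddle is a hub of $\G(F',\theta')$, or $Z(F')$ resolves the hub according to its sign. By the hypothesis for $t=1$, any other hub of $\G(F',\theta')$ is within $o(1)$ of $\B(F,\theta)$, and so does not meet these pieces.
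\end{proof}

\begin{proof}[Proof of Lemma \ref{rice}]
Fix $\theta$. By Part 4 of Lemma \ref{basic}, $\int_{2D}\tau^2\lesssim\eta^2Rn^{4\delta}L^2$. So $O(\theta^2Rn^{6\delta}L^2)$ cells of $D$ lie within distance $2d_0$ of $\{w\ge\eta n^{-\delta}\}$. Let $c$ be another cell that contains a singular point which is not simple. By \eqref{gap}, for a dyadic number $\omega\asymp w(c)$, one of the following occurs within distance $2d_0$ of $c$.
\begin{itemize}
\item[(a)] At some point, $|F|\le\omega$, $|\nabla F|\le\omega^{2/3}$ and $|\nabla^2F|\le\omega^{3/10}$.
\item[(b)] Two saddles have values in $[-\omega,\omega]$ and are at distance between $\ell$ and $2\ell$, for some dyadic $\ell$ with $\omega^{1/3}\lesssim\ell\lesssim1$.
\end{itemize}
We may assume $\|\xi\|_{C^3}\le L$. We shall bound the conditional probability of each event, given $z$, by $L^C\omega^2\rho(z)$. The function $\rho$ will be even and $n^C$-Lipschitz for the $C^2$ norm near $c$, and will satisfy
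\begin{equation}\label{rho}
\Esp_0\rho\lesssim1,\qquad\Esp_0\rho^2\le L^C\eta^{-4},
\end{equation}
where $\Esp_0$ means that $z$ has the law of $\sqrt{1-\eta^2}f$.

In case (a) the three bounds persist, up to constants, on a disc of radius $\omega^{0.37}$. Let $\rho$ be $\omega^{-2.74}$ times the conditional expectation of the area on which they hold. By Part 5 of Lemma \ref{basic},
\[
\Esp_0\rho\lesssim\omega^{7/3+3/5-2.74}\le\omega^{0.19}.
\]
Using only one entry of the Hessian, we also get $\rho\lesssim\omega^{7/3+3/10-2.74}\eta^{-4}\le\omega^{-0.11}\eta^{-4}$. This proves \eqref{rho}.

In case (b) call the saddles $x$ and $y$. At both of them the Hessian has trace $O(\omega)$, and it maps the direction of the segment $xy$ to a vector of length $O(L\ell)$. So both Hessians are $O(L\ell)$. Also $|\nabla^2F(y)|\le|\nabla^2z(y)|+\eta L$. Let $p_{x,y}$ be the conditional density of $(F(x),\nabla F(x),F(y),\nabla F(y))$. By Rice Formula \cite[Chapter 6]{aw} we may take
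\[
\rho=\omega^{-2}\iint_{\ell\le d(x,y)\le2\ell}\ \iint_{|u|,|v|\le\omega}\ell^2\min\big(\ell,\,|\nabla^2z(y)|+\eta\big)^2\,p_{x,y}(u,0,v,0)\,du\,dv\,dx\,dy,
\]
with $x,y$ near $c$. Part 5 of Lemma \ref{basic} gives $\Esp_0\rho\lesssim\ell$ and $p_{x,y}\lesssim\ell^{-5}\eta^{-6}$.

Work in normal coordinates and let $\|z\|\le n$, which fails with negligible probability. The density is negligible unless
\[
|z(y)|+|\nabla z(y)|\le\eta L,\qquad|\nabla z(y)-\nabla z(x)|\le\eta L\ell .
\]
The first condition and the equation $\Delta z=-z$ give $|\nabla^2z(y)|^2\lesssim|\det\nabla^2z(y)|+\eta^2L^2$. Up to a negligible error, $z$ equals its Taylor polynomial of degree $\lfloor L^2\rfloor$. By B\'ezout's theorem, the gradient of this polynomial takes almost every value at most $L^4$ times. The area formula then shows that, for fixed $x$, the integral of $(|\nabla^2z(y)|+\eta)^2$ over the admissible $y$ is at most $L^C\eta^2\ell^2$. Hence $\rho\le L^C\ell^{-1}\eta^{-4}$, and \eqref{rho} follows again.

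Let $\rho_c$ be the sum of the $O(L^2)$ functions $\rho$ obtained from all possible $\omega$ and $\ell$. It remains to bound $\sum_c\rho_c\,\tau(c)^2$. By \eqref{tau} this sum equals $(\eta/n)^2\sum_c\rho_c+C_0\langle Th,h\rangle$, where
\[
T=\int_{20D}\Big(\sum_c\rho_c\,(1+d(c,x))^{2\delta-2}\Big)\,K(x,\cdot)\otimes K(x,\cdot)\,dx .
\]
Part 4 of Lemma \ref{basic} gives $\|\Esp_0T\|\le L^CR^{1+2\delta}$.

Up to a negligible error, $\rho_c$ is an even function of $P_{c,L^2}z$, so its centered chaos expansion starts at order $2$. By Part 1 of Lemma \ref{basic},
\[
|\cov_0(\rho_c,\rho_{c'})|\le L^C\eta^{-4}(1+d(c,c'))^{-1}.
\]
Also $K^2\lesssim(1+d)^{-1}$, the integral of $(1+d)^{-2}$ over $20D\times20D$ is $O(R^2L)$, and the kernel $(1+d)^{2\delta-2}$ has norm $O(R^{2\delta})$ on $L^2$. We expand the Hilbert--Schmidt norm and apply the Cauchy--Schwarz inequality to get
\[
\Esp_0\|T-\Esp_0T\|_{HS}^2\le L^C\eta^{-4}R^{2+4\delta}.
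\]
Under the actual law of $z$ we deduce $\Esp\|T\|\le\varpi^{-1/2}L^C\eta^{-2}R^{1+2\delta}$ and $\Esp\rho_c\le\varpi^{-1/2}L^C\eta^{-2}$. Since $\|h\|^2\le\eta^2n^{2\delta}L^2$, the powers of $\eta$ cancel. The contribution to $\Esp\beta(\theta)$ is at most $\theta^2L^CRn^{4\delta}\varpi^{-1/2}$. Summing over $\theta$ ends the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{transfer}]
Take $w=\tau$, $g=-h$ and $\G=\G(F,1)$. Let $X$ be a union of $O(B+R+\beta^*)$ cells that contains the cells of the system and all the points of $Q$ within distance $1$ of $\B(F,1)\cup\partial Q$.

In \eqref{flow} replace the denominator by $\max(|\nabla F_t|^2,w^{4/3}/4)$. Multiply the field by a cutoff that vanishes near $\B(F,1)\cup\partial Q$ and equals $1$ at distance more than $1/2$ from this set. The time-one map $\phi$ is a homeomorphism that preserves $Q$ and moves points by $O(w^{1/3})$. A zero of $F_t$ that is not $1$-singular for $F$ has $|\nabla F_t|\ge w^{2/3}/2$. Hence, in $Q\setminus X$, the set $Z'=\phi^{-1}(Z(F-h))$ coincides with $Z(F)$ outside the hubs. In a hub contained in $Q\setminus X$, it is one of the two resolutions.

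Call an arc of $\G$ \emph{dirty} if the arc, or a hub at one of its ends, meets $X$. There are $b\lesssim L(B+R+\beta^*)$ dirty arcs. We now follow the $k_*$ rounds of pruning. In each round, a pruned hub is \emph{released} if it lies in a connected pocket with no dirty arc between its hubs. Otherwise it is \emph{frozen}.

The number of ends leaving a set of hubs, loose ends included, is even and submodular. Hence a maximal union of overlapping connected pockets has at most two such ends, and it collapses into at most one arc. We declare an arc of the pruned diagram dirty if it contains a dirty arc, or absorbs such a union that had a dirty arc inside. The number of dirty arcs never increases. A frozen hub is within $J$ arcs of a dirty arc, so $O(k_*b)$ hubs are frozen in all.

Let $X'$ be the union of $X$, the frozen hubs and the hubs of $\Pi^{k_*}\G$. By induction, an arc that is not dirty stands for a part of $\G$ that avoids $X$ and contains only released hubs. The resolution of a pocket does not affect the joining of its outer ends. So the resolution of the released hubs does not affect which points of $\partial X'$ are joined through $Q\setminus X'$. In other words, $Z(F)$ and $Z'$ join the same pairs of such points.

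In each crossing, replace every piece of $Z(F)\setminus X'$ by the piece of $Z'\setminus X'$ with the same ends, and then apply $\phi$. We get $m$ disjoint crossings contained in $Z(F-h)\cup\phi(X')$, which gives the bound on $B'$. Suppose a new crossing meets a cell. Then either it passes through a zero of $F-h$ on the corresponding net circle, or the old crossing came within distance $11$ of the center of the cell. This gives the bound on $\Lambda'$.

Under the last hypothesis of the lemma there are no hubs to consider. It suffices to apply \eqref{flow} near $Z(F)$, with a cutoff near $\partial Q$.
\end{proof}

\section{Notation table}

\begin{tabular}{rl}
$S$, $\nu$, $K$ & the sphere, its radius, the covariance \eqref{eq:K}\\
$Z(f)$, $N(f)$ & zero set, number of nodal domains\\
$M(s)$ & number of long nodal lines, see Theorem \ref{long}\\
$L$, $R$, $D$ & $\log n$, $sL^2$, $D(o,R)$\\
$\Hb$ & harmonics of degree $n$, with reproducing kernel $K$\\
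$A_x$, $Y^x_m$ & generator of the rotations about $x$, its eigenvectors\\
$P_{x,r}$ & projection on the $Y^x_m$ with $|m|\le r$\\
$Q$ & a square, see Lemma \ref{squares}\\
$\Pi$, $\preceq$ & pruning and comparison of diagrams, see \eqref{mono}\\
$p$, $J$, $k_0$ & probability of being free, size of pockets, radius of balls\\
$\tau$, $w=\theta\tau$ & see \eqref{tau}\\
$\B(F,\theta)$, $\beta$, $\beta^*$ & the bad set \eqref{bad} and its size\\
$\G(F,\theta)$ & diagram of $F$ for the window $\theta\tau$
\end{tabular}

\end{document}
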